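\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sX}{\mathsf X}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sv}{\mathsf v}
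\newcommand{\bff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\artanh}{artanh}

\title{Modified bootstrap percolation infection time\\ up to a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Infect the sites of $\bbZ^2$ independently with probability $p$ and then, in rounds, every site having both a horizontal and a vertical infected neighbour. We determine the infection time $\tau$ of the origin in this modified bootstrap percolation model up to a constant factor: with high probability as $p\to0$,
\[\tau=\frac{\Theta(1)}{p^{\lambda_5}\sqrt{\log(1/p)}}\exp\left(\frac{\pi^2}{6p}-\frac{\lambda_2\log(1/p)+\lambda_3}{\sqrt p}+\frac{\lambda_4}{p^{1/4}}\right),\]
with all four constants in closed form. The best previous bounds differ by a factor $\exp(O(1/\sqrt p))$. The constant $\lambda_3$ is strictly larger than the one obtained from local growth.
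\end{abstract}

\section{Introduction}
In \emph{modified two-neighbour bootstrap percolation} a set $A=A_0\subset\bbZ^2$ of \emph{infected} sites evolves according to
\[A_{t+1}=A_t\cup\left\{x\in\bbZ^2:A_t\cap\{x\pm e_1\}\neq\varnothing,\ A_t\cap\{x\pm e_2\}\neq\varnothing\right\}.\]
We write $[A]=\bigcup_tA_t$ for the \emph{closure}. Under $\bbP_p$ each site belongs to $A$ independently with probability $p$, and we study the \emph{infection time} $\tau=\min\{t\ge0:0\in A_t\}$. Statements about $\tau$ are meant with high probability (w.h.p.) as $p\to0$.

Following the work of Aizenman and Lebowitz \cite{AL}, Holroyd \cite{Hol} proved that
\begin{equation}\label{eq:Hol}
\log\tau=\frac{\pi^2+o(1)}{6p}.
\end{equation}
Gravner and Holroyd \cite{GH} showed that the second term is at most $-c/\sqrt p$. Hartarsky \cite{Har} improved this to $-c\log(1/p)/\sqrt p$, which separates the modified model from the classical two-neighbour one \cite{HM}. Very recently, Hartarsky, Maura and Teixeira \cite{HMT} extended the locality method of \cite{HT} to obtain
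\begin{equation}\label{eq:HMT}
-\frac{C}{\sqrt p}\le\log\tau-\frac{\pi^2}{6p}+\frac{\sqrt\kappa\log(1/p)}{2\sqrt p}\le-\frac{\lambda_3^{\mathrm{loc}}}{\sqrt p}+p^{-9/20},
\end{equation}
where $\kappa=2+\sqrt2$ and $\lambda_3^{\mathrm{loc}}=\sqrt\kappa(1+2\log2-\log\sqrt\kappa)\approx3.2748$. They expect $\lambda_3^{\mathrm{loc}}$ to be sharp only for the local model, in which one droplet absorbs single sites. As explained there, no local model of fixed range approximates $\log\tau$ to within $o(1/\sqrt p)$.

We find all the divergent terms of $\log\tau$ for the original, non-local model.

\begin{theorem}\label{th:main}
Set
\begin{gather*}
\lambda_2=\frac{\sqrt\kappa}2\approx0.9239,\qquad\lambda_4=\frac{\Gamma(1/4)^2}{4\sqrt\pi\,\kappa^{1/4}}\approx1.3640,\qquad\lambda_5=\frac{222+13\sqrt2}{128}\approx1.8780,\\
\lambda_3=\sqrt\kappa\left(1+3\log2-\artanh\sqrt{2-\sqrt2}-\frac{\artanh(1/\sqrt2)-\artanh(1/\sqrt\kappa)}{\sqrt2}\right)\approx3.4656,\\
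\cT(p)=\frac{1}{p^{\lambda_5}\sqrt{\log(1/p)}}\exp\left(\frac{\pi^2}{6p}-\frac{\lambda_2\log(1/p)+\lambda_3}{\sqrt p}+\frac{\lambda_4}{p^{1/4}}\right).
\end{gather*}
There exists $C>0$ such that
\[\lim_{p\to0}\bbP_p\left(\cT(p)/C\le\tau\le C\,\cT(p)\right)=1.\]
\end{theorem}

Since $\lambda_3>\lambda_3^{\mathrm{loc}}$, this confirms that the upper bound in Eq.~\eqref{eq:HMT} is not sharp. We also obtain the probability that a large square is internally filled, and hence the critical length, up to constant factors (Proposition~\ref{prop:main}). Of the results quoted above, the proof uses only the upper bound in Eq.~\eqref{eq:Hol}.

\section{Heuristics}
Consider an infected rectangle with both sides close to $x/\sqrt p$. It can gain one line thanks to an infection next to a side, which has probability about $x\sqrt p$. It can also gain $2k$ lines thanks to $k$ infections filling a $k\times k$ square at a corner. Such squares are the percolating permutation matrices counted by Shapiro and Stephens \cite{SS}. Let $v$ be the generating function of the indecomposable ones, and give each line the weight $z/\sqrt p$. Steps involving disjoint sets of sides commute, so inclusion--exclusion in the manner of Cartier and Foata \cite{CF} suggests that the growth rate is given by the first root of
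\[(1-xz)^4-4v(z^2)(1-xz)^2+2v(z^2)^2,\]
that is, by $(1-xz)^2=\kappa v(z^2)$. Integrating this rate over all scales yields $\lambda_2$ and $\lambda_3$. Replacing $v(z^2)$ by $z^2$ yields $\lambda_3^{\mathrm{loc}}$ instead.

The difference of the two sides of the droplet behaves like a random walk in a quadratic potential. The ground state energy of this harmonic oscillator produces $\lambda_4$, and the next order of perturbation theory contributes to $\lambda_5$. A further contribution to $\lambda_5$ comes from sizes between $p^{-1/3}$ and $p^{-1/2}$, where $v$ is close to its singularity. Below $p^{-1/3}$ there is no dominant droplet at all, and the problem is nonlinear.

Finally, let $\rho$ be the density of droplets which grow forever. They expand at speed of order $p$, as in the work of Balister, Bollob\'as and Smith \cite{BBS}, but the corners between two of them are filled at speed of order $1$. The droplets therefore perform a bootstrap percolation of their own, a mechanism also found in \cite{BGMRS}. This process takes over when they cover a proportion of order $1/\log(1/p)$ of the plane, so $\tau$ is of order $p^{-1}(\rho\log(1/p))^{-1/2}$.

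In the proof we treat sizes up to $O(p^{-1/2})$ by a nonlinear recursion. For larger sizes we follow the locality philosophy of \cite{HT,HMT}, but with a range that diverges as $p\to0$. The resulting growth probabilities form the Green function of an explicit difference operator of fourth order. They are nonnegative, so the operator has a maximum principle and it is enough to exhibit sub- and supersolutions (see \cite{EFW} for this technique in enumeration).

Although the proof does not rely on it, the computation can be tested. With $v(z^2)$ replaced by $z^2$, it predicts a polynomial factor $p^{1.506\dots}$ in the density of local droplets. The four smallest values of $p$ in the exact data of \cite{HT2} give the successive effective exponents $1.485$, $1.490$ and $1.493$.

\section{Preliminaries}
Throughout, $p$ is small enough, $\theta=1-p=e^{-q}$ and $\eps=\sqrt p$. We fix a large constant $K$ and set
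\[k_0=\lceil\log^2(1/p)\rceil,\qquad M=\lceil K/\eps\rceil,\qquad N=\lceil2\log(1/p)/q\rceil,\qquad L=\lceil p^{-3}\rceil.\]
Positive constants $c,C$, and those implicit in $O$ and $\asymp$, do not depend on $p$. They may depend on $K$ unless we say otherwise.

Distances are in $\ell^\infty$, and two sets \emph{touch} if their distance is at most $1$. A rectangle $R$ of width $a$ and height $b$ has \emph{size} $|R|=m=a+b$, and we put $d=a-b$. Let $R^+$ be the set of sites touching $R$, and $S\vee T$ the smallest rectangle containing $S\cup T$. If two rectangles touch, then $[S\cup T]=S\vee T$. Their \emph{overlap} $|S|+|T|-|S\vee T|$ is then nonnegative, and it vanishes only if they meet corner to corner. We call $R$ \emph{filled} if $[A\cap R]=R$, and denote the probability of this by $I(R)=I(a,b)$.

A \emph{block} is a finite set $B$ whose closure is a rectangle. We write $|B|=|[B]|$, and $\#B$ for its cardinality. Every row and column of $[B]$ meets $B$. The closure of a finite set is obtained by successively merging touching rectangles \cite{AL,Hol}. Hence a block with at least two points is a disjoint union of two blocks with touching closures. Also, a filled rectangle of size at least $k\ge2$ contains one of size in $[k,2k)$. We use the Harris and BK inequalities freely.

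Define $\rho$ by $\cT(p)=p^{-1}(\rho\log(1/p))^{-1/2}$. Most of our work goes into the next statement.

\begin{proposition}[Filling probability]\label{prop:main}
\leavevmode
\begin{enumerate}
\item[(i)] A given square of side $n\ge N$ contains a filled rectangle of size at least $N$ with probability at most $Cn^2\rho$.
\item[(ii)] A given square of side $7L$ contains a filled rectangle with both sides at least $L$ with probability at least $cL^2\rho$.
\item[(iii)] If $|R|\le2N$, then $I(R)\le Cp\,e^{-c\min(|R|,1/p)}$.
\end{enumerate}
\end{proposition}

It follows that $I(n,n)\asymp\min(1,n^2\rho)$ for $n\ge7L$, and that $I(n,n)\to1$ if $n^2\rho\to\infty$. Indeed, w.h.p.\ all segments of length $L$ in a square of side $\lceil1/\rho\rceil$ meet $A$, and such a square, once infected, w.h.p.\ goes on growing line by line.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\ell_0=(\rho\log(1/p))^{-1/2}$. In both parts we tile $\bbZ^2$ by square \emph{cells} of side $\ell$.

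\emph{Upper bound.} Take $\ell=\lceil C_1\ell_0\rceil$ with $C_1$ large. By (ii), each cell independently contains a filled rectangle with sides at least $L$ with probability at least $2/\log(1/p)$. Call such cells active. By Eq.~\eqref{eq:Hol}, the modified process on cells, started from the active ones, w.h.p.\ reaches the cell of the origin within $1/p$ rounds. Each round takes at most $2\ell$ steps of the original process. So it suffices to show that w.h.p.\ all active cells within distance $\ell/p^2$ of the origin are completely infected by time $O(\ell/p)$.

Consider the strip $\{1,\dots,j\}\times\{1,\dots,k\}$ with $k=\lceil pj/2\rceil$. Scanning its columns in order, we see that it contains infections $(x_i,i)_{i\le k}$ with $x_1\le\dots\le x_k$ with probability at least $\bbP(\mathrm{Bin}(j,p)\ge k)\ge1-e^{-cpj}$. W.h.p.\ this holds for all strips with $L\le j\le4\ell$ within distance $2\ell/p^2$ of the origin, in all four orientations. If the row below the strip is infected, then by induction $(x,i)$ is infected within time $x+i$ for $x\ge x_i$. The whole strip is then infected within time $O(j)$. Thus an infected square of side $j$ grows by $k$ in every direction in time $O(j)$. Summing a geometric series gives the claim.

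\emph{Lower bound.} Take $\ell=\lceil c_1\ell_0\rceil$ and $t=\lceil c_2\ell/p\rceil$ with $c_1,c_2$ small. We may delete all infections outside $[-t,t]^2$. Mark a cell if it contains the lower left corner of a filled rectangle of size in $[N,2N)$. The marks are $1$-dependent and, by (i), have probability at most $p'=Cc_1^2/\log(1/p)$. Let $\cB$ be the closure of the union of the $9\times9$ squares of cells centred at marked cells.

If these squares fill a rectangle of cells with long side $j$, then any nine consecutive short lines of it contain a marked cell. For $j\le3\log(1/p)$ this has probability at most $(9jp')^{j/18}\le e^{-5j}$. If $0\in\cB$, then either such a rectangle with $j\le\log(1/p)$ contains $0$, or there is one with $\log(1/p)\le j\le3\log(1/p)$ at one of $O(p^{-2})$ locations. Hence w.h.p.\ $0\notin\cB$.

Shrink each component of $\cB$ on all sides by $\ell$ to get $\cB_1$, and by $3\ell$ to get $\cB_3$. All components of $\cC=[A\setminus\cB_3]$ have size less than $N$, so w.h.p.\ $0\notin\cC$ by (iii). Start the process from $\cB_3\cup\cC\supset A$ and suppose that a site outside $\cB_1\cup\cC$ is infected by time $t$. The first such site is adjacent to a side of a component of $\cB_1$, say the top one.

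From this site, walk to earlier infected neighbours outside $\cC$, horizontally whenever possible, until reaching $\cB_3$. This can be done because $\cC$ is closed. The walk has at most $t$ steps and descends at least $2\ell$ rows. Each of its vertical steps starts from a horizontal neighbour of $\cC$. Looking at the first descent from each row, we find disjoint filled rectangles $T_1,\dots,T_n\subset[-t,t]^2$ of sizes less than $N$ such that:
\begin{itemize}
\item $T_{j+1}$ meets the row just below $T_j$;
\item the horizontal distances between consecutive rectangles sum to at most $2t$;
\item $2\ell\le\sum_j|T_j|\le3\ell$.
\end{itemize}
Such sequences are a version of the waves of \cite{BBS}. Let $\lambda=C_2p$. The expected number of sequences in which the rectangles of size at most $1/p$ have total size at least $\ell$ is at most
\[Ct^2e^{2\lambda t-c\ell}\sum_{n\ge1}\bigg(\frac C\lambda\sum_{a+b<N}(a+b)^3I(a,b)e^{c\min(a+b,1/p)}\bigg)^n.\]
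By (iii) this tends to $0$ if $c$ is small, $C_2$ is large and then $c_2$ is small. Any other sequence includes $n'=\lceil\ell/N\rceil$ rectangles of size above $1/p$, whose consecutive distances sum to $O(t)$. There are at most $t^2p^{-Cn'}$ choices for these, each of probability at most $e^{-cn'/p}$. Hence w.h.p.\ there is no sequence, and $\tau>t$.
\end{proof}

We end this section by introducing the growth rate. Write $B_1\oplus B_2$ (resp.\ $B_1\ominus B_2$) for the block obtained by placing $[B_2]$ corner to corner with $[B_1]$, to its north-east (resp.\ south-east). A block is \emph{indecomposable} if it is not a $\oplus$-sum.

\begin{lemma}[Diagonal sums]\label{lem:sum}
Let $R_1,R_2$ meet corner to corner and $B\subset R_1\cup R_2$. Then $[B]=R_1\vee R_2$ if and only if $[B\cap R_i]=R_i$ for $i=1,2$.
\end{lemma}
\begin{proof}
Among the components of $[B\cap R_1]$ and $[B\cap R_2]$, only those containing the two meeting corners can touch. Their join touches no other component.
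\end{proof}

Consequently each block is a $\oplus$-sum of indecomposable ones in a unique way. Comparing the extreme columns shows that no block is both a $\oplus$-sum and a $\ominus$-sum.

The total overlap of the merges building a block $B$ is $2\#B-|B|$. Let $v_k$ be the number of indecomposable blocks, up to translation, with $k$ points and size $2k$. For $k\ge2$ these are exactly the $\ominus$-sums with $k$ points and size $2k$. So, as in \cite{SS}, $v(w)=\sum_kv_kw^k$ satisfies $v=w+v^2/(1-v)$, that is,
\begin{equation}\label{eq:v}
w=\frac{v(1-2v)}{1-v},\qquad v(w)=\frac{1+w-\sqrt{1-6w+w^2}}4.
\end{equation}
With $z_0=\sqrt2-1$ and $a_0=\sqrt{z_0/\kappa}$ we have $v(z_0^2e^{-2s})=1/\kappa-a_0\sqrt s+O(s)$ as $s\downarrow0$.

\begin{definition}[Growth rate]\label{def:rate}
For $x\ge0$, define $z(x)\in(0,z_0]$ and $H(x)\in(0,1]$ by
\[H(x)=1-xz(x)=\sqrt{\kappa v(z(x)^2)}.\]
\end{definition}

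Taking $H$ as the parameter in Eq.~\eqref{eq:v}, we see that $z$ and $H$ are decreasing and analytic on $[0,\infty)$, and analytic in $1/x$ at infinity. By convexity $\kappa v(z^2)\le(z/z_0)^2$. Thus
\begin{equation}\label{eq:rate}
\frac1{z(x)}\le x+3,\qquad\log\frac{z_0}{z(x)}=4a_0^2x^2+O(x^3),\qquad H(x)=\frac{\sqrt\kappa}x+O(x^{-2}).
\end{equation}

\section{Proof of Proposition~\ref{prop:main}}
Section~\ref{sec:small} deals with sizes up to $M$, and Sections~\ref{sec:range} and~\ref{sec:barriers} with larger ones. The two regimes are joined in Section~\ref{sec:glue}.

\subsection{Small droplets}\label{sec:small}
Set $x_m=\eps m/2$ and
\[\omega^+(a,b)=\exp\left(\frac{d^2}{2m}+\frac{d^4}{4m^3}\right),\qquad\omega^-(a,b)=\exp\left(-\frac{2d^2}m\right).\]
The logarithms of $\omega^\pm$ are Lipschitz and homogeneous of degree one. The first is convex and the second concave, so $\omega^+$ is submultiplicative and $\omega^-$ is supermultiplicative.

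\begin{proposition}[Small droplets]\label{prop:small}
For $m\le M$ we have $I(a,b)\le C\prod_{j\le m}\eps/z(x_j)$. For $M/2\le m\le M$ and both signs,
\[\sum_{a+b=m}I(a,b)\,\omega^\pm(a,b)\asymp\sqrt\eps\prod_{j=1}^m\frac\eps{z(x_j)}.\]
\end{proposition}

Let $u_m=z_0x_m$ and $U_{m,l}=(l+1)u_mu_{m-1}\cdots u_{m-l+1}$, with $U_{m,0}=1$. For each sign and a large constant $C$, define $\bff^\pm_m=(F_m,V_m,Y_m)$ for $m\ge2$ recursively by
\begin{equation}\label{eq:system}
\begin{aligned}
Y_m&=z_0^2\1_{m=2}+\sum_{l+k+k'=m}U_{m,l}\left(1+\1_{l\ge1,\,k<k'}\pm\frac{Cl^2\min(k,k')}m\right)_+V_kY_{k'}+\sum_lU_{m,l}\Xi_{m-l},\\
V_m&=Y_m+\sum_{k+k'=m}F_kY_{k'},\\
F_m&=\sum_lU_{m,l}\left(\left(1\pm Cl^2/m\right)_+V_{m-l}+\Xi_{m-l}\right).
\end{aligned}
\end{equation}
Here $l\ge0$, and all sequences vanish at indices below $2$. For the minus sign $\Xi=0$, and for the plus sign
\[\Xi_m=\sum_{o\ge1}(C\eps)^{\lceil o/2\rceil}\sum_{\substack{k+k'=m+o\\k,k'<m}}F_kF_{k'}.\]

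\begin{lemma}[Peeling]\label{lem:peel}
For $m\le M$,
\[\sum_{a+b=m}I(a,b)\omega^+(a,b)\le(\eps/z_0)^mF^+_m,\qquad\sum_{a+b=m}I(a,b)\omega^-(a,b)\ge c(\eps/z_0)^mF^-_m.\]
\end{lemma}
\begin{proof}
Consider blocks up to translation and give $B$ the weight $p^{\#B}(z_0/\eps)^{|B|}\omega^\pm([B])$. A side of $B$ is \emph{loose} if, after deleting the corresponding boundary line of $[B]$, the remaining points fill the remaining nonempty rectangle. For each sign we choose a class of blocks. Within this class, let $F_m$ be the total weight of the blocks of size $m$. Let $V_m$ be the weight of those whose north and east sides are not loose, and $Y_m$ the weight of the indecomposable ones among the latter. Since Eq.~\eqref{eq:system} is monotone, it suffices to verify it with $\le$, resp.\ $\ge$. In both cases the second line follows from Lemma~\ref{lem:sum} by splitting off the last indecomposable summand.

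\emph{Upper bound.} We use the minimal blocks, that is, those having no proper subset with the same closure. The union bound then reduces the claim to the inequalities above. A loose line of a minimal block contains exactly one point, and deleting it leaves a minimal block.

Add a column with one point on a prescribed side, obtaining dimensions $(a,b)$, and put $r=d/m$. Each position of the point multiplies the weight by at most $C\eps$. By convexity, all positions together multiply it by at most
\[\eps z_0b\exp(\partial_a\log\omega^+)=u_m(1-r)\exp\left(r-r^2/2+r^3-3r^4/4\right)\le u_m.\]
The same holds for rows.

Given two adjacent sides, peel the first as long as it is loose, and then the second. If $l$ lines are removed, the ways of putting them back have total weight at most $U_{m,l}$. If we are about to remove a corner of the current rectangle, of size $m'$ say, we stop instead. The blocks at which we stop in this way have weight at most $C\eps F_{m'-1}$, which the term $o=1$ of $\Xi_{m'}$ accounts for. Removing a point other than a corner never turns a different side from non-loose to loose. Peeling the north and east sides thus gives the third line of Eq.~\eqref{eq:system}.

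For the first line, peel the south and west sides of a block $B$ counted by $Y_m$, with $m>2$. Unless we stop as above, we reach a block $B'$ of size $m'=m-l$ with at least two points and no loose side. There are three cases.

If $B'$ is a $\ominus$-sum, split off its last summand. By symmetry such $B'$ have weight at most $\sum_{k+k'=m'}V_kY_{k'}$.

If $B'=B_1\oplus B_2$ with $B_2$ indecomposable, $|B_1|=k$ and $|B_2|=k'$, then the weight of such $B'$ is at most $V_kY_{k'}$. As $B$ is indecomposable, $l\ge1$ and some peeled point lies in a row or column of $B_2$. When $k\ge k'$ we use this to replace $U_{m,l}$ by $U_{m,l}Clk'/m'\le2CU_{m,l}l^2k'/m$.

Otherwise $B'$ is a union of two smaller minimal blocks with overlap $o=o_1+o_2\ge1$, where $o_1$ is the number of common columns and $o_2$ the number of common rows. Its weight is at most $(C\eps)^o$ times the product of theirs. Given the two blocks and $o_1$, there are at most two horizontal relative positions, unless $o_1$ is the smaller of the two widths, in which case there are at most $M$. In the latter case $o_1\ge2$, since otherwise one block is a protruding vertical segment and $B'$ has a loose side. The same applies vertically. So this case is accounted for by $\Xi_{m'}$.

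\emph{Lower bound.} We use the blocks with exactly one point on each boundary line. As $\theta^{ab}\ge c$, each of them equals $A\cap R$ with probability at least $cp^{\#B}$.

Add to such a block a column with one point, which is in neither the top nor the bottom row. The result is still in the class. Moreover, any one of the three other sides that was not loose remains so for all but two positions of the point. To see this, delete that side. At most one component of the closure of the remaining points is adjacent to the new column. A point which does not touch it is isolated. A point in one of its rows merely extends it by one column, and then it touches no other component. This leaves the two diagonal positions.

Hence we may add $i$ columns on one side and then $j$ rows on another in at least $(b-8)_+^i(a-8)_+^j$ ways, such that at each step no non-loose side becomes loose except the one being extended. If these two sides were not loose initially, peeling inverts the operation. For $m$ above a constant and $1\le l\le m/2$ we claim that
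\begin{equation}\label{eq:add}
\sum_{i+j=l}(b-8)_+^i(a-8)_+^j\,\frac{\omega^-(a+i,b+j)}{\omega^-(a,b)}\ge(l+1)(m/2)^le^{-Cl^2/m}.
\end{equation}
If $|d|\le m/2$, the geometric mean of the terms $(i,j)$ and $(j,i)$ is at least
\[(m/2)^l\exp\left(-\frac{Cl^2}m-\frac{ld^2}{m^2}+\frac{2ld^2}{m(m+l)}\right)\ge(m/2)^le^{-Cl^2/m}.\]
If $|d|>m/2$, the single term in which all steps decrease $|d|$ is at least $(m/2)^le^l$. This proves Eq.~\eqref{eq:add}, and with it the third line of Eq.~\eqref{eq:system}. (For the excluded values of $m$ and $l$ the positive parts vanish.)

For the first line, add $l$ lines on the west and south of a block $B'$ without loose sides. We take either $B'$ a $\ominus$-sum, or $B'=B_1\oplus B_2$ with $B_2$ indecomposable and $|B_1|=k<k'=|B_2|$. By Lemma~\ref{lem:sum} the available weight is at least $V_kY_{k'}$ for each admissible $(k,k')$ in each case. In the second case we require that $l\ge1$ and that the first added point lies in a row or column of $B_2$. This costs a factor $1-Ck/m$ in the terms used for Eq.~\eqref{eq:add}.

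It remains to check that the result is indecomposable. Each added point shares a line with an earlier one, so a decomposition $D_1\oplus D_2$ of the result induces one of $B'$. This is impossible in the first case. In the second it forces $B_2\subset D_2$. Then the first added point is in $D_2$, although it lies west or south of all of $B'$, a contradiction.
\end{proof}

Let $\bff^0$ be the solution of Eq.~\eqref{eq:system} for $\eps=0$. Its generating function in the variable $\zeta$ is $(v/(1-v),v/(1-v),v)$ with $v=v(z_0^2\zeta^2)$. By singularity analysis \cite[Chapter VI]{FS},
\begin{equation}\label{eq:f0}
\bff^0_k=\frac{a_0}{\sqrt\pi}k^{-3/2}\1_{k\text{ even}}\,(2,2,1)+O(k^{-5/2}).
\end{equation}

\begin{lemma}[Perturbative range]\label{lem:pert}
Let $n_0=c_0\eps^{-2/3}$ with $c_0$ a small constant. For $m\le n_0$ and both signs,
\[\bff^\pm_m=\bff^0_m+\eps a_0^2\1_{m\text{ odd}}\,(2,2,1)+O\left(\eps m^{-1/3}+\eps^2m^{3/2}\right),\]
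where the implicit constant does not depend on $c_0$.
\end{lemma}
\begin{proof}
Identify sequences with their generating functions. Put $(r_F,r_V,r_Y)=\bff^\pm-\bff^0$, $e=F-V$ and $\bar e=Y-z_0^2\zeta^2-VY$. Then
\begin{gather*}
r_F=r_V+e,\qquad(1-v)r_V=\frac{r_Y}{1-v}+ve+r_Fr_Y,\\
r_Y=\frac{(1-v)^2}{1-4v+2v^2}\left(\frac{v(ve+r_Fr_Y)}{1-v}+\bar e+r_Vr_Y\right).
\end{gather*}
Assume inductively that the coefficients of $r_F,r_V,r_Y$ of index below $m$ are at most $C_1\eps$ in modulus, where $C_1^2c_0^{3/2}\le1$. Then $\bff^\pm_k=O(k^{-3/2})$ for $k<m$. Since $\sum_kV^0_k=\sqrt2-1$, Eq.~\eqref{eq:system} gives, for $k\le m$,
\[e_k=4u_kY^0_{k-1}+O(\eps/k+C_1\eps^2k),\qquad\bar e_k=2\sqrt2\,u_kY^0_{k-1}+O(\eps/k+C_1\eps^2k).\]
At $v=1/\kappa$ we have $4v^2/(1-v)+2\sqrt2=8z_0$. Hence the large bracket above has coefficients
\[4z_0^2a_0\eps(\pi k)^{-1/2}\1_{k\text{ odd}}+O(\eps/k+C_1^2\eps^2k).\]
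By Eq.~\eqref{eq:v} the factor in front of it is $v'(z_0^2\zeta^2)$. For $k\ge1$ its coefficients are $a_0(2z_0^2)^{-1}(\pi k)^{-1/2}\1_{k\text{ even}}+O(k^{-3/2})$. Convolving, we get $r_{Y,m}=\eps a_0^2\1_{m\text{ odd}}+O(\eps m^{-1/3}+C_1^2\eps^2m^{3/2})$. The other two components follow, as $(1-1/\kappa)^{-2}=2$. For $C_1$ large this also closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Set $s_m=\log(z_0/z(x_m))$ and $H_m=H(x_m)$. For large constants $\Lambda$ and $C_2$, let
\begin{gather*}
\Omega_m=\eps^2m^{3/2}\exp\Big(\sum_{j\le m}s_j\Big),\qquad\chi_m=\frac{\Lambda m}{n_0+m/\Lambda^2}+\Lambda(\eps m)^{2/3},\\
\mathbf e^\pm_m=\left(H_m^{-2}\pm C_2\eps,\ 1,\ (1-H_m^2/\kappa)/\sqrt2\right).
\end{gather*}
The function $\chi$ is increasing, concave and bounded on $[0,M]$. By Lemmas~\ref{lem:peel} and~\ref{lem:pert} and since $\omega^-\le1\le\omega^+$, it suffices to prove componentwise that
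\begin{equation}\label{eq:ind}
\bff^+_m\le e^{\chi_m}\Omega_m\mathbf e^+_m,\qquad\bff^-_m\ge e^{-\chi_m}\Omega_m\mathbf e^-_m\qquad(n_0/4\le m\le M).
\end{equation}
For $m\le n_0$ this holds when $\Lambda$ is large, since $\bff^\pm_m\asymp\eps\asymp\Omega_m$ by Lemma~\ref{lem:pert}. We proceed by induction, with constants independent of $\Lambda$ and $C_2$. Fix $m>n_0$ and write $s=s_m$, $H=H_m$, $v=H^2/\kappa$ and
\[\eta=\frac1{m\sqrt s}\left(\frac{n_0}m+s^{1/3}\right).\]
By Eq.~\eqref{eq:rate}, $\sqrt s=a_0\eps m(1+O(\sqrt s))$ and $ms\asymp(m/n_0)^3$. In particular $c\eps/\sqrt s\le\eta\le C\sqrt s$. For $k\le m/2$, Taylor's formula gives
\[\frac{\Omega_{m-k}}{\Omega_m}=e^{-sk}\left(1+\frac{sk^2}m-\frac{3k}{2m}\right)+O\left(\Big(\frac{\sqrt s\,k}m+\frac{k^2}{m^2}\Big)e^{-csk}\right).\]
Combining this with Eq.~\eqref{eq:f0} and Lemma~\ref{lem:pert}, we obtain
\begin{align}
\sum_{k\le n_0/4}\bff^\pm_k\frac{\Omega_{m-k}}{\Omega_m}&=\sum_k\bff^0_ke^{-sk}+\left(\frac{a_0}{4m\sqrt s}-\frac{3a_0}{4m\sqrt s}+\frac{\eps a_0^2}{2s}\right)(2,2,1)+O(\eta)\nonumber\\
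&=\left(\frac v{1-v},\frac v{1-v},v\right)+O(\eta).\label{eq:cancel}
\end{align}
This cancellation is what dictates the power $m^{3/2}$ in $\Omega_m$. It holds equally for $m\ge n_0/2$. Furthermore,
\begin{equation}\label{eq:U}
U_{m,l}\frac{\Omega_{m-l}}{\Omega_m}=(l+1)\Big(1-\frac lm\Big)^{3/2}\prod_{m-l<j\le m}(1-H_j),
\end{equation}
where $1-H_j\le\min(1-c,C\eps m)$ and $H_j=H+O(\eps l)$. So these numbers decay geometrically in $l$ and sum to $H^{-2}+O(\eps)$.

Divide Eq.~\eqref{eq:system} by $e^{\pm\chi_m}\Omega_m$. Call a term \emph{principal} if it does not involve $\Xi$ and those of $l$ and $\min(k,k')$ that appear in it are at most $n_0/4$. For the minus sign we discard all other terms. For the plus sign, those with $l>n_0/4$ contribute $O(\eps)$ by Eq.~\eqref{eq:U}. If $k+k'\asymp m$ and $n_0/4<k\le k'$, then
\[\frac{\Omega_k\Omega_{k'}}{\Omega_{k+k'}}\le\eps^2k^{3/2}e^{-csk},\qquad\chi_k+\chi_{k'}-\chi_{k+k'}\le\frac{2kk'}{\Lambda n_0^2}+\Lambda(\eps k)^{2/3}\le\left(\frac C\Lambda+o(1)\right)sk.\]
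So these terms contribute $O(\eps^2s^{-5/2})=O(\eta)$. The same bounds and $\Omega_{j+1}\le C\Omega_j$ show that the terms involving $\Xi$ contribute $O(\eps)$.

In the principal terms, apply Eq.~\eqref{eq:ind} at the larger index $j$. This produces a factor $e^{\mp(\chi_m-\chi_j)}$, which works in our favour; replace it by $1$ for the moment. The corrections $\pm Cl^2\min(k,k')/m$ and the variation of $\mathbf e^\pm$ contribute $O(\eps\sum_kk^{-1/2}e^{-csk})=O(\eta)$. By Eqs.~\eqref{eq:cancel} and~\eqref{eq:U}, the three right-hand sides therefore become
\begin{gather*}
\frac v{H^2}+\Big(\frac2{H^2}-1\Big)\frac v{\sqrt2}+O(\eta)=\frac{1-v}{\sqrt2}+O(\eta),\\
\frac{1-v}{\sqrt2}+\frac v{\sqrt2}+\frac v{H^2}+O(\eta)=1+O(\eta),\qquad H^{-2}+O(\eps).
\end{gather*}
The last error is absorbed by $C_2$. In the first two lines, restore the factor in the terms with $l=0$ whose smaller index $k$ is even and at most $\max(2,c/(s+\chi'_m))$. For these, $\bff^\pm_k\ge ck^{-3/2}$ and $\chi_m-\chi_{m-k}\ge k\chi'_m$. We thereby gain at least $c\chi'_m/\sqrt{s+\chi'_m}$. Since $\chi'_m\ge c\Lambda\eta\sqrt s$, the gain is at least $c\sqrt\Lambda\,\eta$. For $\Lambda$ large this proves Eq.~\eqref{eq:ind} for $Y_m$, $V_m$ and $F_m$, in this order.
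\end{proof}

\subsection{Growth with finite range}\label{sec:range}

\begin{definition}[Moves]
A \emph{move} replaces a rectangle $S$ by $S\vee B$, where $B\subset A\setminus S$ is a block of size at most $k_0$ whose closure touches $S$. A rectangle admitting no move is \emph{stable}. Let $G(S,R)$ be the probability that $S$ \emph{reaches} $R$ by a possibly empty sequence of moves. A rectangle is \emph{thick} if both its sides are at least $3k_0$.
\end{definition}

The event that $S$ reaches $R$ depends only on $A\cap R\setminus S$. Two observations will be used repeatedly.

First, if the closure of a block $B\not\subset S$ touches $S$, then so does some component of $[B\setminus S]$. Hence a stable rectangle containing $S$ contains everything that $S$ reaches, and the order of the moves is irrelevant.

Second, let a block $B$ avoid $S^+$ while $[B]$ touches $S$. Since every line of $[B]$ meets $B$, the rectangle $[B]$ contains a corner of $S^+$ and sticks out of $S^+$ in both directions there.

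For $S\subset T$, let $Q(S,T)$ be the probability that $S$ is stable for $A\cap T$. On functions of the dimensions $(a,b)$, let $\sS_1,\sS_2$ be the shifts of $a$ and $b$ by $+1$, and set $\sS=\sS_1\sS_2$ and $\sD_i=1-\sS_i$. Define
\[\cL\psi(S)=\sum_{T\supset S}Q(S,T)\,(\sD_1^2\sD_2^2\psi)(T).\]

\begin{lemma}[Green function]\label{lem:green}
If $\psi$ decays exponentially in $m$, then $\sum_{R\supset S}G(S,R)\,\cL\psi(R)=\psi(S)$.
\end{lemma}
\begin{proof}
The growth of $S$ inside $T$ ends at a unique rectangle, so $\sum_{S\subset R\subset T}G(S,R)Q(R,T)=1$. Multiply by $(\sD_1^2\sD_2^2\psi)(T)$ and sum over $T\supset S$. The right-hand side telescopes in each of the four margins of $T$ around $S$.
\end{proof}

Set $\alpha=\theta^a$, $\beta=\theta^b$, $t=t_m=\theta^{m/2}$ and
\begin{gather*}
h_0=\frac{\sqrt{pt}}{1-t},\qquad\mu=\frac q{1-t},\qquad\xi=1-\frac{(1-\alpha)(1-\beta)}{(1-t)^2}=\frac{2h_0^2}p\left(\cosh\frac{qd}2-1\right)\in[0,1],\\
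g(a,b)=\prod_{j=1}^{a-1}(1-\theta^j)\prod_{j=1}^{b-1}(1-\theta^j)\prod_{j=1}^{m-1}(1-t_j)^{-2}.
\end{gather*}
We have $\sS_1g/g=(1-\alpha)/(1-t)^2$, and for fixed $m$ the function $g$ is smallest when $|d|\le1$. Therefore, for $S\subset R$,
\begin{equation}\label{eq:g}
\frac{g(R)}{g(S)}\le\prod_{|S|\le j<|R|}\frac{1+t_j}{1-t_j},\qquad g(R)\ge\prod_{j<|R|}\frac1{1-t_j}.
\end{equation}
We also need the operators
\begin{gather*}
\sP=1-(1-\beta)\sS_1,\qquad\sQ=1-(1-\alpha)\sS_2,\qquad\sa=p\alpha\sS,\qquad\sbb=p\beta\sS,\\
\scc_1=p^2\alpha^2\sS\sS_2,\qquad\scc_2=p^2\beta^2\sS\sS_1,\qquad\sX=\sP\sQ-\sa=\sQ\sP-\sbb.
\end{gather*}
A hat denotes conjugation by $g$, as in $\hat\sX=g^{-1}\sX g$. Then
\begin{equation}\label{eq:conj}
\begin{gathered}
\hat\sP=1-(1-\xi)\sS_1,\qquad\hat\sQ=1-(1-\xi)\sS_2,\qquad\hat\sa+\hat\sbb=(2h_0^2+p\xi)(1-\xi)\frac{(1-t_m)^2}{(1-t_{m+1})^2}\sS,\\
\hat\sbb\hat\sa=h_0^4\left((1-\xi)^2+O(\mu)\right)\sS^2,\qquad\hat\scc_1=\frac{p^2\alpha^2(1-\xi)(1-\theta\beta)}{(1-t_{m+1})^2(1-t_{m+2})^2}\sS\sS_2.
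\end{gathered}
\end{equation}

\begin{lemma}[Generator]\label{lem:gen}
On thick rectangles of size at least $M$,
\[\hat\cL=\hat\sX^2-(\hat\sa+\hat\sbb)\hat\sX-\hat\sbb\hat\sa-\hat\scc_1\hat\sP-\hat\scc_2\hat\sQ-4\hat\sv\hat\sX+2\hat\sv^2+\sum_{i+j\le Ck_0}O\left(2^{-i-j}h_0^4\mu\right)\sS_1^i\sS_2^j,\]
where $\hat\sv=\sum_{2\le k\le k_0/2}v_k(h_0^2(1-\xi))^k\sS^k$ and the constants do not depend on $K$.
\end{lemma}
\begin{proof}
By the second observation, $Q(S,T)=\theta^{\#(T\cap S^+\setminus S)}\prod(1-\pi(i,j))$, with one factor for each corner of $S^+$. Here $i,j$ are the margins of $T$ adjacent to this corner. The number $\pi(i,j)$ is the probability that, within these margins, $A\setminus S^+$ contains a block of size at most $k_0$ whose closure contains the corner. Expand $Q$ as a combination of indicators that the horizontal margins are at least $i_1,i_2$ and the vertical ones at least $j_1,j_2$. By telescoping, $\cL$ is obtained on replacing each indicator by $\sS_1^{i_1+i_2}\sS_2^{j_1+j_2}$.

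\emph{The local part.} Let $\sA=\alpha\sS_2$ and $\sB=\beta\sS_1$, which commute. The power of $\theta$ alone gives
\[\cL_0=\sum_{k,l=0}^2\binom2k\binom2l\sB^k\sA^l\sD_1^{2-k}\sD_2^{2-l}=\sB\sA\sX+\sB\sX\sD_2+\sA\sX\sD_1+\sX\sD_1\sD_2,\]
since $\sX=\sB\sA+\sB\sD_2+\sA\sD_1+\sD_1\sD_2=\sA\sP+\sP\sD_2$. We have the commutators $[\sD_1,\sX]=\sa\sP$, $[\sD_2,\sX]=\sbb\sQ$, $[\sA,\sa]=\scc_1$ and $[\sP,\sbb]=\scc_2$. Hence
\[\sX^2-\cL_0=\sP\sbb\sQ+\sA\sa\sP+\sa\sP\sD_2=(\sa+\sbb)\sX+\sbb\sa+\scc_1\sP+\scc_2\sQ.\]

\emph{One corner.} Let $\Delta_{ij}=\pi(i,j)-\pi(i-1,j)-\pi(i,j-1)+\pi(i-1,j-1)$. It vanishes unless $2\le i,j\le k_0$. We claim that
\begin{equation}\label{eq:corner}
\Delta_{ij}=\1_{i=j\le k_0/2}\,v_ip^i+O\left(C^{i+j}p^{\lceil(i+j+1)/2\rceil}\right).
\end{equation}
Let $D$ be the $i\times j$ rectangle placed corner to corner with $S$. Call $A$ bad if it contains a block $B$ with $[B]\supset D$, $|B|\le3k_0$ and $2\#B>i+j$. Up to translation there are at most $C^nk^{2(2n-k)}$ blocks with $n$ points and size $k$. Indeed, a merge has four possible relative positions if its overlap is zero and $O(k^2)$ otherwise, and at most $2n-k$ merges are of the second kind. (Overlaps are tracked in a similar spirit in \cite[Section 3]{HMT}.) Summing over $n$ and $k$, the probability of being bad is within the error term of Eq.~\eqref{eq:corner}.

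Suppose that $A$ is not bad and that the alternating sum of the four indicators defining $\Delta_{ij}$ is nonzero. Then some block as in the definition of $\pi(i,j)$ reaches the last column, and some such block reaches the last row. Their union $B$ must be a permutation matrix filling $D$, and it contains every other such block. A sub-block of $B$ whose closure contains the corner is an initial summand of $B$ along the diagonal issued from this corner. So the alternating sum is $1$ if $B$ has no proper such summand and $|B|\le k_0$, and it is $0$ otherwise. Conversely, any matrix of the former kind in a set $A$ which is not bad gives the value $1$. This proves Eq.~\eqref{eq:corner}.

\emph{Expansion.} Each shift costs at most $2/(1-t)$ after conjugation, and $\eps/(1-t)\le3/K$. So all the sums below converge geometrically. A term with a single factor $\Delta_{ij}$ equals $-\Delta_{ij}\theta t^2\sS_1^i\sS_2^j\sX$, except that the coefficients of $\sX$ are evaluated at $(a+1,b+1)$ instead of $(a+i,b+j)$. After conjugation this changes them by $O((i+j)\mu)$. By Eq.~\eqref{eq:corner}, and since $t^2(p/(1-t)^2)^k=h_0^{2k}+O(C^kK^{6-2k}h_0^4\mu\1_{k\ge3})$, these terms give $-4\hat\sv\hat\sX$ up to the stated error. In the same way, the two pairs of opposite corners give $2\hat\sv^2$.

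Every remaining term involves two adjacent corners and carries a factor $t^2$. Let $l\ge8$ be the sum of the indices of its factors $\Delta$. As two of them share a side, their total shift is at most $l-2$. A further shift on an unused side comes with a factor $O(1-t)$. So the term is $O(t^2p(C\eps/(1-t))^{l-2})$, which is again within the error.
\end{proof}

\subsection{Barriers}\label{sec:barriers}
For real $m\ge M$, set $h=\sqrt{h_0^2+K^2q^2}$ and $H=H(1/h)$. Define
\begin{gather*}
\bar H=\sqrt\kappa\,h,\qquad E=\sqrt{\frac{qh}{8\sqrt\kappa}},\qquad\nu=\Big(\frac qh\Big)^{1/4},\qquad\delta=\frac{K^2q^2}{h^2},\qquad\ell=\frac{h'}h,\\
\eta=\mu(\sqrt h+\nu),\qquad\gamma=\frac{\mu\nu}E,\qquad\chi=\frac\kappa2\ell+\frac{\mu t}{2\sqrt2}.
\end{gather*}
For a constant $\Lambda$ and each sign, let
\begin{align*}
r^\pm&=-E+\frac\ell8-\frac{3q}{64\kappa}+\chi\pm\frac32\Lambda\eta,&w^\pm(m)&=\prod_{M\le j<m}(1-H-r^\pm)(j),\\
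y^2&=2\bar H\left(E+\frac38\ell\mp\frac12\Lambda\eta\right)d^2,&u^\pm&=e^{-y^2/2}\left(1+\frac E{16\bar H}(y^2-y^4)\right).
\end{align*}

\begin{lemma}[Barriers]\label{lem:barrier}
If $\Lambda$ is large and $K$ is large in terms of $\Lambda$, then on thick rectangles of size at least $M$ the functions $\psi^\pm=gw^\pm(u^\pm\pm\gamma)$ satisfy
\[\cL\psi^+\ge h^3\mu\nu\,gw^+,\qquad\cL\psi^-\le h^3\left(C\delta h-\mu\nu-c\gamma\xi\right)gw^-.\]
\end{lemma}
\begin{proof}
In this proof constants depend on neither $\Lambda$ nor $K$, and we omit the superscripts. We have $h+\nu^4=O(1/K)$, $E\asymp h\nu^2$ and $\mu\asymp q+\sqrt q\,h$. Therefore
\begin{equation}\label{eq:orders}
\mu/E\asymp\nu^2+\sqrt h,\qquad E\nu^2\asymp q,\qquad hE=O(\eta),\qquad qh=O(\mu\nu),\qquad\Lambda\eta=O(\mu).
\end{equation}
Each differentiation of the parameters in $m$ gains a factor $O(\mu)$. Let $\phi=e^{-y^2/2}$, and put
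\[s=H+r,\qquad1-\zeta=(1-s)(1-\xi),\qquad\sigma=h_0^2(1-H)^2,\qquad\lambda=H^2-\sigma.\]
By Definition~\ref{def:rate}, $H^2=\kappa v(\sigma/(1-\delta))$. A tilde denotes conjugation by $gw$. So $\tilde\sP=1-(1-\zeta)\sS_1$, $\tilde\sQ=1-(1-\zeta)\sS_2$ and
\begin{equation}\label{eq:X}
\tilde\sX=\tfrac14(\tilde\sP+\tilde\sQ)^2-\tfrac14(\tilde\sP-\tilde\sQ)^2-\tfrac12(\tilde\sa+\tilde\sbb).
\end{equation}

\emph{Error classes.} We use the variables $(m,d)$, which $\sS_1$ and $\sS_2$ shift by $(1,1)$ and $(1,-1)$. Write $\cG(f)$ for a function whose derivatives $\partial_m^i\partial_d^j$ are $O(f\mu^i(h\nu)^je^{-cy^2})$ as $p\to0$, for any fixed $i,j\ge0$ and $c<1/2$. Write $\cQ(f)$ for a function $(f_0(m)+f_1(m)y^2)\phi$ with $f_0^{(i)},f_1^{(i)}=O(f\mu^i)$. Our admissible error is
\[\cE=\cQ(\eta)+\cG(\mu\nu+\delta E).\]
Note that $u=\phi+\cG(\nu^2)$. Since $q|d|\asymp\nu^3|y|$, we also have $\xi u=\bar\xi u+\cG(q\nu+\delta E)$, where $\bar\xi=qh^2d^2/4=2\bar HE^2d^2$.

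Call the operators $\xi$, $r$, $\partial_m$ and $h^{-1}\partial_d^2$ \emph{small}. Each of them maps $\cG(f)$ to $\cG(Ef)$, and maps $u$ to $\cQ(E)+\cG(q)$. By Eq.~\eqref{eq:orders}, the following therefore send $u$ into $h\cE$:
\begin{itemize}
\item one small operator times $O(h^2)$;
\item two small operators times $O(h)$, or two of which one is $\partial_m$;
\item three small operators.
\end{itemize}

\emph{The Gaussian part.} Expand Eq.~\eqref{eq:X} by Taylor's formula, using Eq.~\eqref{eq:conj}. By the symmetry $d\mapsto-d$, derivatives in $d$ come in pairs. With the rules above we get
\begin{align*}
\tilde\sX u&=\left((s+\xi-\partial_m)^2-\partial_d^2-\sigma\right)u+h\cE=\left(\lambda+\mathsf H+(r+\bar\xi)^2\right)u+h\cE,\\
\mathsf H&=2\bar H\left(r+\bar\xi-\partial_m-\ell/2\right)-\partial_d^2.
\end{align*}
Put $e=\frac38\ell\mp\frac12\Lambda\eta$. Up to $\cQ(\eta)$ we have $\bar\xi\phi=(E-e)y^2\phi$ and $-\partial_m\phi=\frac34\ell y^2\phi$. Also $-\partial_d^2\phi=2\bar H(E+e)(1-y^2)\phi$. Hence, up to $h\cE$,
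\begin{align*}
\mathsf H\phi&=2\bar H\left(\chi-\frac{3q}{64\kappa}\pm\Lambda\eta(1+y^2)\right)\phi,\\
\mathsf H(u-\phi)&=\frac{E^2}8(y^2-1-\partial_y^2)\left((y^2-y^4)\phi\right)=E^2\left(\tfrac34-(y^2-1)^2\right)\phi,\\
(r+\bar\xi)^2u&=E^2(y^2-1)^2\phi.
\end{align*}
As $\frac34E^2=2\bar H\cdot3q/(64\kappa)$, it follows that
\[\tilde\sX u=\lambda u+2\bar HJ+h\cE,\qquad J=\left(\chi\pm\Lambda\eta(1+y^2)\right)\phi=\cQ(\mu).\]
We now apply $\tilde\sX$ again. The operator $\tilde\sX-\lambda$ maps $\cG(f)$ to $\cG(hEf)$, and $[\tilde\sX,\lambda]u=-2\bar H\lambda'\phi+h^3\cE$. For the other terms we use Eq.~\eqref{eq:conj} and $\mu|d|=O(\nu|y|)$. With $\bar v=v(\sigma)-\sigma$, we obtain
\begin{align*}
\tilde\sX^2u&\simeq\lambda^2u+4\lambda\bar HJ-2\bar H\lambda'\phi,&(\tilde\sa+\tilde\sbb)\tilde\sX u&\simeq2\sigma\lambda u+4\sigma\bar HJ,&\tilde\sbb\tilde\sa u&\simeq\sigma^2u,\\
(\tilde\scc_1\tilde\sP+\tilde\scc_2\tilde\sQ)u&\simeq2h^2\mu t\bar H\phi,&\tilde\sv\tilde\sX u&\simeq\bar v\lambda u,&\tilde\sv^2u&\simeq\bar v^2u.
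\end{align*}
Here $\simeq$ means equality up to $O(h^3)\big(\eta(1+y^2)\phi+(\mu\nu+\delta E)\sqrt\phi\big)$. The last sum in Lemma~\ref{lem:gen}, applied to $u$, is $\simeq0$.

In $\tilde\cL u$, the multiples of $u$ add up to $Du$, where
\[D=\lambda^2-2\sigma\lambda-\sigma^2-4\bar v\lambda+2\bar v^2=\left(H^2-\kappa v(\sigma)\right)\left(H^2-(2-\sqrt2)v(\sigma)\right)\asymp\delta h^4.\]
In the remaining terms we may replace $\sigma$, $\lambda$ and $\lambda'$ by $h^2$, $(\kappa-1)h^2$ and $2(\kappa-1)h^2\ell$. Those not involving $\Lambda$ then cancel, because $4\sqrt2\chi=4(\kappa-1)\ell+2\mu t$. Thus
\begin{equation}\label{eq:Lu}
\tilde\cL u\simeq D\phi\pm4\sqrt{2\kappa}\,h^3\Lambda\eta(1+y^2)\phi.
\end{equation}

\emph{The flat part.} Absorbing $\gamma$ into $w$ changes $s$ by $O(\mu)$, so we still have $s=H+O(E)$. For all $d$ we have $\zeta\asymp h+\xi$. By the formula for $\xi$, the derivatives of $\zeta$ of order $j$ are $O(E^j\zeta)$. So in Lemma~\ref{lem:gen} we may treat $\zeta$ and $\sigma(1-\xi)$ as constants, at a cost $O(E\zeta^3)$. The coefficients of $\tilde\scc_1$ and $\tilde\scc_2$ are $O(\mu\zeta^2)$. With $v_*=v(\sigma(1-\xi))\le(1-\delta)H^2/\kappa$, we get
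\[\gamma^{-1}\tilde\cL\gamma=(\zeta^2-\kappa v_*)\left(\zeta^2-(2-\sqrt2)v_*\right)+O(E\zeta^3)\ge\zeta^3\left(c\xi+c\delta h-CE\right).\]
If the last bracket is negative, then $\zeta\asymp h$. Hence
\begin{equation}\label{eq:Lgamma}
\tilde\cL\gamma\ge h^3\left(c\gamma(\xi+\delta h)-C\mu\nu\right).
\end{equation}

\emph{Conclusion.} We have $\xi\ge c(1-\delta)Ey^2$ and $E=O(h\nu^2)$. So $\gamma(\xi+\delta h)+\Lambda\eta\phi$ exceeds any prescribed multiple of $\mu\nu$, for all $y$, once $\Lambda$ and $K$ are large. Moreover $\gamma\ge c\nu^3$, so $\delta E\sqrt\phi\le C\sqrt\nu\,\delta h(\phi+\gamma)$. Both claims now follow from Eqs.~\eqref{eq:Lu} and~\eqref{eq:Lgamma}.
\end{proof}

From now on $\Lambda$ and $K$ are fixed. On $[M,N]$ we have $h\asymp h_0$ and $\mu\asymp-h_0'/h_0$. Therefore
\begin{equation}\label{eq:eta}
\int_M^N\eta=O(1),
\end{equation}
so that $w^+\asymp w^-$ on $[M,N]$. Also $r^\pm\le0$ and $H+r^\pm\ge2q$ everywhere. In particular, Lemma~\ref{lem:green} applies to $\psi^\pm$.

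Let $g_\infty=\lim_{a,b\to\infty}g$, $W=gw^+$ and $W_*=g_\infty w^+(N)$. If $t=O(p)$, then
\begin{equation}\label{eq:ginf}
g\ge c\,g_\infty e^{(\alpha+\beta)/p},\qquad\text{and }g\asymp g_\infty\text{ if }\alpha+\beta=O(p).
\end{equation}
Let $\Psi(S)$ be the probability that $S$ reaches a rectangle of size at least $N$.

\begin{lemma}[Growth probability]\label{lem:growth}
\leavevmode
\begin{enumerate}
\item[(a)] If $S$ is thick and $|S|\ge M$, then $\sum_RG(S,R)W(R)\le Cp^{-5}W(S)$.
\item[(b)] If $S$ is thick and $M\le|S|\le N$, then $\Psi(S)\le CW(S)/W_*$. For any $S$ with $N\le|S|\le2N$ we have $\Psi(S)\le p^{-C}W(S)/W_*$.
\item[(c)] If $|S|=M+6$ and $d=O(\sqrt M)$, then $S$ reaches a rectangle with both sides in $[L,3L]$ with probability at least $cW(S)/W_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:green} and~\ref{lem:barrier},
\begin{equation}\label{eq:sumG}
\sum_RG(S,R)\,(h^3\mu\nu W)(R)\le\psi^+(S)\le CW(S),
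\end{equation}
which gives (a). The second part of (b) follows from Eq.~\eqref{eq:ginf}, since $H=O(p)$ beyond $N$. Below, $n=\lceil1/p\rceil$.

(b) Perform moves one at a time, revealing only the sites within distance $k_0$ of the current rectangle. Stop at the first rectangle $S_*$ of size at least $N$, and let $\alpha,\beta$ refer to it, so that $\alpha\beta\asymp p^2$. Condition on the revealed sites and consider two requirements:
\begin{itemize}
\item on each of the four sides, some line at distance between $n/2$ and $n$ from $S_*$ has no infection within distance $n$ of $S_*$;
\item no two infections touch among the sites whose horizontal and vertical distances to $S_*$ both lie in $[n/3,2n]$.
\end{itemize}
By the Harris inequality they hold with probability at least $c(1+(\alpha+\beta)/p)^{-2}$. The four lines then bound a stable rectangle. So the growth ends at some $R\supset S_*$ with $|R|\le N+5n$, and $g(R)\ge cg_\infty(1+(\alpha+\beta)/p)^2$ by Eq.~\eqref{eq:ginf}. The growth ends at a given $R$ of size at least $N$ with probability at most $G(S,R)p^4$. Hence
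\[g_\infty\Psi(S)\le C\sum_{N\le|R|\le N+5n}G(S,R)\,p^4g(R).\]
For these $R$ we have $h^3\mu\nu\asymp p^4$ and $w^+\asymp w^+(N)$, so Eq.~\eqref{eq:sumG} concludes.

(c) Here $y=O(1)$ and $\nu,\gamma\to0$ as $p\to0$, so $\psi^-(S)\ge cW(S)$. By Lemma~\ref{lem:barrier}, $\cL\psi^-(R)>0$ forces $h=O(p)$ and $\xi=O(p)$, and hence $\alpha+\beta\le Cp$. In that case $\cL\psi^-(R)\le CW_*t^4$, by Eq.~\eqref{eq:ginf} and $H+r^-\ge2q$. Thus Lemma~\ref{lem:green} gives
\begin{equation}\label{eq:good}
\sum_RG(S,R)\,t_{|R|}^4\ge cW(S)/W_*,
\end{equation}
where we sum over $R$ with $\alpha+\beta\le Cp$ and $|R|\le L$. Larger $R$ may be omitted because the right-hand side is at least $e^{-C/p}$.

Let $J_R$ be the set of east neighbours of the top $n$ sites of the last column of $R$. Let $R=R_0\subset R_1\subset\cdots$ be obtained by alternately adding $n$ columns on the east and $n$ rows on the north. Consider the event $\mathcal F_R$ that:
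\begin{itemize}
\item $S$ reaches $R$;
\item there is no infection in $R^+\setminus(R\cup J_R)$, nor outside $R^+$ within distance $k_0$ of its corners;
\item $J_R$ meets $A$, as does every new row of every $R_j$, and every new column but the first meets $A$ below its top $n$ sites.
\end{itemize}
The second condition has probability at least $ct^4$. Given it, $J_R$ and the first new row meet $A$ with probability at least $c$, while any other new line of $R_j$ fails with probability at most $Cpe^{-j/2}$. So $\bbP_p(\mathcal F_R)\ge cG(S,R)t^4$. On $\mathcal F_R$ all the $R_j$ are reached, and one of them has both sides in $[L,3L]$.

By Eq.~\eqref{eq:good} it remains to show that the events $\mathcal F_R$ are disjoint. Suppose that $\mathcal F_R$ and $\mathcal F_{R'}$ occur and that the east side of $R'$ is not to the west of that of $R$. For $A\setminus J_{R'}$, the rectangle $R'$ is stable and $S$ reaches $R$, so $R\subset R'$. If the east sides are aligned, then $R=R'$ by symmetry. Otherwise $R'\supset J_R$. The infections required by $\mathcal F_R$ then show, line by line, that $R'$ contains every $R_j$, which is absurd.
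\end{proof}

\subsection{Joining the scales}\label{sec:glue}
Let $Z=\prod_{j\le M}(1-H(x_j))^{-1}$. For $m\le M$, Stirling's formula gives
\[g(a,b)\prod_{j\le m}\eps x_j\asymp\frac{m^{3/2}}{\sqrt{ab}}\exp\bigg(m\sum_{k\ge1}\frac{(d/m)^{2k}}{2k(2k-1)}\bigg).\]
The exponent is at most $d^2/(2m)+d^4/(5m^3)$, so this quantity lies between $c\sqrt m$ and $C\sqrt m\,\omega^+$. By Proposition~\ref{prop:small}, for $C_1$ large,
\begin{equation}\label{eq:Z}
\sum_{a+b=m}I(a,b)g(a,b)\le CZ\quad(M/2\le m\le M),\qquad\sum_{\substack{a+b=M\\|d|\le C_1\sqrt M}}I(a,b)g(a,b)\ge cZ.
\end{equation}

\begin{lemma}[Droplet density]\label{lem:const}
We have $Z/W_*\asymp\rho$.
\end{lemma}
\begin{proof}
The classical estimate $\prod_{j\ge1}(1-e^{-qj})\asymp q^{-1/2}e^{-\pi^2/(6q)}$ gives $g_\infty\asymp e^{\pi^2/(3p)}$. Let $\Phi=-\log(1-H)$. We have $1/h_0(m)=2\sinh(qm/4)/\eps$, which equals $x_m(1+O(p))$ for $m\le M$. Using also $h-h_0=O(q^2/h_0)$ and Eqs.~\eqref{eq:orders} and~\eqref{eq:eta}, we get
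\[\log\frac Z{W_*}=-\frac{\pi^2}{3p}+\sum_{j\ge1}\Phi(1/h_0(j))+\int_M^Nr^++O(1).\]
We evaluate the last two terms up to $O(1)$. Firstly,
\[\int_M^NE=\frac{\sqrt2}{(\kappa p)^{1/4}}\int_0^\infty\frac{\mathrm du}{\sqrt{2\sinh u}}+O(1)=\frac{2\lambda_4}{p^{1/4}}+O(1).\]
Since $h(M)\asymp1$, $h(N)\asymp p$ and $\mu t=2(\log(1-t))'$,
\[\int_M^N(r^++E)=\left(\frac18+\frac\kappa2-\frac1{2\sqrt2}+\frac3{32\kappa}\right)\log p+O(1)=\frac{78+13\sqrt2}{64}\log p+O(1).\]
Secondly, $\Phi(x)=-\log x-\log z(x)$ is decreasing. By Stirling's formula for $j\le1/\eps$, the sum over $j$ therefore equals the corresponding integral plus $\frac14\log p+O(1)$. As $\Phi(x)=\sqrt\kappa/x+O(x^{-2})$, that integral is
\[\frac{2\eps}q\int_0^\infty\frac{\Phi(x)\,\mathrm dx}{\sqrt{1+px^2/4}}=\frac2\eps\left(\sqrt\kappa\log\frac4\eps+\lim_{X\to\infty}\Big(\int_0^X\Phi-\sqrt\kappa\log X\Big)\right)+O(1).\]
Integrate by parts, use $x/(1-H)=1/z$, and substitute $s=\sqrt{(1-2v)/(1-v)}$ with $v=H^2/\kappa$. By Eq.~\eqref{eq:v},
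\[\int_0^X\Phi=X\Phi(X)+\int_{H(X)}^1\frac{\mathrm dH}z=X\Phi(X)+\sqrt\kappa\int_{\sqrt{2-\sqrt2}}^{s_X}\left(\frac1{1-s^2}-\frac1{2-s^2}\right)\mathrm ds,\]
where $\artanh s_X=\log(2X)+o(1)$. So the limit above is $\lambda_3-\sqrt\kappa\log4$. Finally, $(78+13\sqrt2)/64+1/4=2\lambda_5-2$, which is the power of $p$ in $\rho$.
\end{proof}

The next lemma shows that it is never worthwhile to absorb a large rectangle.

\begin{lemma}[Absorption]\label{lem:absorb}
Let $|T|=k\le2N$ and $m\ge\max(k,M/2)$. Then
\[I(T)\prod_{m\le j<m+k}\frac{1+t_j}{1-t_j}\le De^{-c\min(k,1/p)}\]
holds with $D=C$ if $k\le M$. It holds with $D=p^{-C}$ if $k>M$ and $I(T)W(T)\le p^{-6}Z$.
\end{lemma}
\begin{proof}
In both cases $I(T)\le D\prod_{j\le k}(1-t_j+3\eps\sqrt{t_j})$. For $k\le M$ this follows from Proposition~\ref{prop:small} and Eq.~\eqref{eq:rate}. For $k>M$ it follows from Eqs.~\eqref{eq:rate} and~\eqref{eq:g}, together with $r^+\le0$ and $h\le h_0+Kq$. So it suffices to bound the product over $j\le k$ of
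\[\left(1-t_j+3\eps\sqrt{t_j}\right)\frac{1+t_{m+j}}{1-t_{m+j}}.\]
As $t_{m+j}\le t_j^2$, each factor is at most $1+30\sqrt{t_j}/K$, and $\sum_{j\le k}\sqrt{t_j}\le4\min(k,1/p)$. For $j\le\min(k,1/p)/4$ we have $t_{m+j}\le t_j^5$ and $t_j\ge0.88$, so the factor is at most $0.6$. Since $K$ is large, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
\emph{Parts (i) and (iii).} Let $R$ be filled, with $M\le|R|\le2N$. Starting from the block $A\cap R$, repeatedly split the current block into two blocks with touching closures and pass to the larger one. Stop as soon as:
\begin{enumerate}
\item[(1)] the current block has a side shorter than $4k_0$, or else
\item[(2)] both parts have size less than $M$, or else
\item[(3)] both parts have size more than $k_0$.
\end{enumerate}
Call the closure $S$ of the current block a \emph{source} of the corresponding type. Then $|S|\ge M$, and either $S=R$, or $S$ is thick and reaches $R$. Let $\Sigma_i(S)$ be the probability that $A\cap S$ contains a block with closure $S$ of type $i$. This event is independent of $A\setminus S$. In what follows, sums over $S$ and $R$ are up to translation.

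For type (1) we have $I(S)\le(4k_0p)^{|S|-4k_0}$, while $W(S)\le(C/\eps)^{|S|}$ by Eq.~\eqref{eq:g}. Hence $\sum_S\Sigma_1(S)W(S)\le e^{-M}$.

For type (2), let the parts have closures $T_1,T_2$ of sizes $m\ge k$ and overlap $o$. Then $\max(M/2,M-k)\le m<M$, and there are at most $4(o+1)M^{\min(o,2)}$ relative positions. By Eq.~\eqref{eq:g} and Lemma~\ref{lem:absorb}, $I(T_2)W(T_1\vee T_2)\le Ce^{-ck}(C\eps)^og(T_1)$. So the BK inequality and Eq.~\eqref{eq:Z} give $\sum_S\Sigma_2(S)W(S)\le CZ$.

We now show by induction on $n\le2N$ that
\begin{equation}\label{eq:boot}
\sum_{M\le|R|\le n}I(R)W(R)\le p^{-6}Z.
\end{equation}
We may start the splitting from a minimal block, so that both parts are always strictly smaller than their union. The induction hypothesis, the BK inequality, Eq.~\eqref{eq:g} and Lemma~\ref{lem:absorb} then give $\sum_{|S|\le n}\Sigma_3(S)W(S)\le p^{-C}e^{-ck_0}Z$. By Lemma~\ref{lem:growth}(a), the left-hand side of Eq.~\eqref{eq:boot} is at most $Cp^{-5}Z$, which completes the induction.

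Part (iii) follows from Lemma~\ref{lem:absorb} for $|R|>M$, and from $I(R)\le(C\eps)^{|R|}$ for $|R|\le M$. For (i), the square contains a filled rectangle of size in $[N,2N)$, and hence a source which reaches it. By Lemma~\ref{lem:growth}(b) and Lemma~\ref{lem:const}, this has probability at most
\[n^2\sum_{|S|\le2N}(\Sigma_1+\Sigma_2+\Sigma_3)(S)\,\Psi(S)\le Cn^2Z/W_*\le Cn^2\rho.\]

\emph{Part (ii).} Consider the rectangles $R$ of size $M$ with $|d|\le C_1\sqrt M$ in the central square of side $L$. In coordinates where $R=\{1,\dots,a\}\times\{1,\dots,b\}$, set
\[\mathbf x_R=(a+1,b+1),\qquad\mathbf y_R=(0,b+2),\qquad\mathbf z_R=(-1,0).\]
Let $\bar R\supset R^+$ be the smallest rectangle containing $R$ and these three sites. Then $|\bar R|=M+6$ and $W(\bar R)\asymp p^{-3}g(R)$. Call $R$ a \emph{seed} if:
\begin{itemize}
\item $R$ is filled and $A\cap\bar R\setminus R=\{\mathbf x_R,\mathbf y_R,\mathbf z_R\}$, so that $R$ reaches $\bar R$;
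\item $\bar R$ reaches a rectangle with both sides in $[L,3L]$;
\item no rectangle $T$ of size at most $M$ touching $R$ is filled by $A\setminus R^+$.
\end{itemize}
It suffices to show that a seed exists with probability at least $cL^2Z/W_*$.

The first condition has probability at least $cp^3I(R)$; condition on it. A rectangle $T$ violating the third condition contains a corner of $R^+$. If it contains $i$ of the sites $\mathbf y_R,\mathbf z_R$, then its overlap with $\bar R$ is at least $2i+1$. By Eq.~\eqref{eq:g} and Lemmas~\ref{lem:growth}(b) and~\ref{lem:absorb}, the conditional probability that $T$ is so filled and the second condition holds is at most
\[p^{-i}I(T)\Psi(\bar R\vee T)\le C\eps e^{-c|T|}W(\bar R)/W_*.\]
Sum over $T$ and compare with Lemma~\ref{lem:growth}(c). We find that $R$ is a seed with probability at least $cI(R)g(R)/W_*$. By Eq.~\eqref{eq:Z}, the expected number of seeds is at least $cL^2Z/W_*$.

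Two distinct seeds $R,R'$ cannot touch. Indeed, $\mathbf x_R\in R'$ and $\mathbf x_{R'}\in R$ cannot both hold, so assume that $\mathbf x_R\notin R'$. If the seeds touched, some component of $[A\cap R'\setminus R]$ would violate the third condition for $R$.

Finally, let $R,R'$ be disjoint seeds. Grow $R$ until it first meets $R'$ or has size at least $N$. If it does not meet $R'$, we have an event of probability at most $I(R)I(R')\Psi(R)$. Otherwise let $S$ be the last rectangle disjoint from $R'$. Then $|S\vee R'|\le|S|+M+k_0$, and $S\vee R'$ reaches size at least $N$. By independence, Eq.~\eqref{eq:g} and Lemmas~\ref{lem:growth} and~\ref{lem:absorb}, both $R$ and $R'$ are seeds with probability at most
\[I(R)I(R')\Big(\Psi(R)+\sum_SG(R,S)\Psi(S\vee R')\Big)\le p^{-Ck_0}e^{-cM}\,\frac{I(R)g(R)}{W_*}.\]
There are at most $L^2M$ choices of $R'$. So the expected number of pairs of seeds is negligible compared with the expected number of seeds, and the Bonferroni inequality completes the proof.
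\end{proof}

\end{document}
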